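# Lagrangian tori in ℂⁿ are smoothly unknotted for n ≥ 5

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dimitroglou Rizell and Evans proved that all monotone Lagrangian tori in $\mathbb C^n$ are smoothly isotopic when $n\ge5$ is odd. We prove that all Lagrangian tori in $\mathbb C^n$ are smoothly isotopic for every $n\ge 5$, with no monotonicity assumption. The same holds for Lagrangian embeddings of any product of odd-dimensional spheres. The main step is a linking theorem: the class in which such a Lagrangian links a disjoint Lagrangian plane is a multiple of a class of Maslov index two. The proof uses microlocal sheaves.

## 1. Introduction

For a Lagrangian $L\subset\mathbb C^n$, write $\lambda$ and $\mu$ for its area and Maslov classes. A circle in $\mathbb C$, oriented to have positive area, has $\mu=2$. If $L$ is orientable, $\mu$ takes even values.

### Known results

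Dimitroglou Rizell and Evans [DE, Theorems A, B and Corollary C] proved the following for **monotone** tori in $\mathbb C^n$.

- A $K_1$-monotone torus is nullhomologous in the complement of a disjoint $K_2$-monotone torus if $K_1\le K_2$.
- For $n\ge4$, monotone tori that are homotopic through Lagrangian immersions are smoothly isotopic.
- For odd $n\geq5$, all monotone tori are smoothly isotopic.

Monotonicity has been removed in two settings. For $n=2$, the self-linking class of every Lagrangian torus vanishes [EP], and all Lagrangian tori are Lagrangian isotopic [DGI]. Linking in that dimension is studied in [C, CD]. For $S^1\times S^{n-1}$, Nemirovski [Ne], extending Borrelli [Bo], classified all Lagrangian embeddings up to smooth isotopy for $n\ge 3$, using a surgery special to that manifold. To my knowledge, the smooth isotopy problem for general Lagrangian tori was open in every dimension $n\ge3$.

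### New results

Call a manifold an *odd product* if it is a product of odd-dimensional spheres. Tori are the main example. By Gromov's theorem that closed Lagrangians in $\mathbb C^n$ are not exact, an odd product with a Lagrangian embedding has a circle factor. None of the following statements assumes monotonicity.

**Theorem 1.** *Let $M$ be an odd product of dimension $n$, for example $T^n$.*

*(a) If $n\ge5$, any two Lagrangian embeddings $M\to\mathbb C^n$ are smoothly isotopic. In particular, every Lagrangian torus is smoothly isotopic to the Clifford torus.*

*(b) If $n=4$, two Lagrangian embeddings that are homotopic through Lagrangian immersions are smoothly isotopic.*

*(c) If $n=3$, any two Lagrangian embeddings are smoothly isotopic up to connected sum with a smooth knot $S^3\subset\mathbb R^6$.*

Part (a) fails for $T^4$; see the end of §2. I do not determine whether the knot in (c) can be nontrivial.

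**Theorem 2.** *Let $M=S^1\times M'$ be an odd product of dimension $n\ge2$, and let $j:M\to\mathbb C^n$ be a Lagrangian embedding. The pushoff of $j(M)$ along $i\,dj(\partial_\theta)$ is nullhomologous in $\mathbb C^n\setminus j(M)$.*

Let $N\geq 2$. Suppose a closed oriented Lagrangian $L\subset\mathbb C^N$ is disjoint from an affine Lagrangian subspace $\Pi$. Its *linking class* $c\in H_1(L;\mathbb Z)$ is the Poincaré dual of the restriction of a generator of $H^{N-1}(\mathbb C^N\setminus\Pi;\mathbb Z)$.

**Theorem 3.** *If $L$ is an odd product and $c\ne0$, then $c$ is an integer multiple of a class $\beta\in H_1(L;\mathbb Z)$ with $\mu(\beta)=2$ and $\lambda(\beta)>0$.*

For example, a product of two centred circles of different radii links the plane $z_1=\bar z_2$, and $\beta$ is the smaller circle.

For disjoint $L_1,L_2\subset\mathbb C^n$, let $\ell_1\in H_1(L_1)\cong H_n(\mathbb C^n\setminus L_1)$ be the class of $L_2$. Define $\ell_2$ symmetrically.

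**Corollary 4.** *Let $L_1,L_2\subset\mathbb C^n$, $n\geq 2$, be disjoint Lagrangian odd products with $(\ell_1,\ell_2)\neq0$. Then $\ell_i=\pm k\beta_i$ for some $k\in\mathbb Z$ and integral classes $\beta_i$ with*
$$\mu(\beta_1)+\mu(\beta_2)=2,\qquad \lambda(\beta_1)+\lambda(\beta_2)>0 .$$

This applies to all pairs of tori. It complements [DE, Theorem A] but does not contain it.

All of these results follow from one formula.

**Proposition 5.** *Let $L\subset\mathbb C^N$ be a Lagrangian odd product disjoint from $\Pi$. Suppose that $\lambda$ is an integral class and that $\lambda(c)\ne0$. Then*
$$2\lambda(c)=a\,\mu(c)$$
*for some positive integer $a$.*

To prove it, we stack thin "doubled" sheaves along the front of $L$ until we meet an obstruction, at thickness $a$. With loop-space coefficients the obstruction is a nonzero element of an integral domain, which forces the stack to have rank zero. We then compute a secondary Euler characteristic of the stack in two ways.

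Doubling is due to Guillermou [Gu], and its circle-valued version for rational Lagrangians to Asano and Ike [AI]. The choice of coefficients is modelled on Damian's lifted Floer homology [Da]; see also [Li]. The count is in the spirit of torsion arguments such as [AK]. The passage from Theorem 2 to Theorem 1 follows [Bo, DE, Ne], and I claim no novelty for that step.

## 2. The theorems follow from Proposition 5

**Proof of Theorem 3.** Deform $L$ by small closed one-forms in a Weinstein neighbourhood, and dilate about a point of $\Pi$. These operations preserve $c$ and $\mu$. They realise every area class in an open cone $\mathcal U\subset H^1(L;\mathbb R)$ containing $\lambda$.

Apply Proposition 5 to the integral classes $\lambda'\in\mathcal U$ with $\lambda'(c)\ne0$. It shows that $\mu(c)\ne0$, and that the rational class $\beta=2c/\mu(c)$ satisfies $\lambda'(\beta)\in\mathbb Z_{>0}$. These classes $\lambda'$ are the lattice points of a nonempty open cone, so they generate $H^1(L;\mathbb Z)$. Hence $\beta$ is integral.

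We have $\mu(\beta)=2$ and $c=\frac{\mu(c)}2\beta$. By density of rational rays, the nonzero linear function $\lambda'\mapsto\lambda'(\beta)$ is nonnegative on the open set $\mathcal U$. It is therefore positive there. ∎

**Proof of Corollary 4.** Let $\overline{\mathbb C^n}$ denote $\mathbb C^n$ with the opposite symplectic form. The odd product $L_1\times L_2\subset\mathbb C^n\times\overline{\mathbb C^n}$ is Lagrangian and misses the diagonal. Its Maslov and area classes are $\mu_1-\mu_2$ and $\lambda_1-\lambda_2$.

Its linking class $c$ is dual to the pullback $u$ of a generator of $H^{2n-1}(\mathbb C^n\setminus0)$ under $(z_1,z_2)\mapsto z_1-z_2$. The values of $u$ on product cycles are linking numbers, so $c=(\pm\ell_1,\pm\ell_2)$. Apply Theorem 3 and write $\beta=(\beta_1,-\beta_2)$. ∎

**Proof of Theorem 2.** For a small nowhere vanishing one-form $\eta$ on $M$, let $j_\eta$ be its graph in a Weinstein neighbourhood of $j(M)$. Put
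$$\varphi_\eta:M\times M\to\mathbb C^n\setminus0,\qquad \varphi_\eta(x,y)=j_\eta(x)-j_{-\eta}(y).$$
The homotopy class of $\varphi_\eta$ depends only on the homotopy class of $\eta$ among nowhere vanishing forms.

Take $\eta$ to be a small multiple of $d\theta$, so that $j_{\pm\eta}$ are Lagrangian. Define $u$ and $c$ for this pair as in the previous proof. Since $M'$ carries a nowhere vanishing one-form, $\eta$ is homotopic to $-\eta$. If $s$ swaps the factors of $M\times M$, then
$$\varphi_\eta\circ s=-\varphi_{-\eta}\simeq\varphi_\eta .$$
Thus $s^*u=u$. Since $s$ has degree $(-1)^n$, we get $s_*c=(-1)^nc$.

Suppose $c\ne0$. The class in Theorem 3 then has the form $\beta=(b,(-1)^nb)$. Its Maslov index is $\mu(b)-(-1)^n\mu(b)$, which is divisible by $4$ because $\mu(b)$ is even. This contradicts $\mu(\beta)=2$.

So $c=0$, and $j_\eta(M)$ is nullhomologous in the complement of $j_{-\eta}(M)$. Sliding $j_{-\eta}$ to $j$ shows the same in the complement of $j(M)$. Finally, $i\,dj(\partial_\theta)$ corresponds to a one-form that is nowhere zero on $\partial_\theta$. That form is homotopic to $\pm\eta$, and hence to $\eta$. ∎

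**Proof of Theorem 1.** Write $M=S^1\times M'$. This manifold is parallelisable; fix a framing $\zeta_1,\dots,\zeta_n$. Let $M^\circ$ be the complement of a ball, and let $V$ be the Stiefel manifold of real $(n+1)$-frames in $\mathbb C^n$.

We use the Haefliger–Hirsch theorem ([HH]; see also [DE, §6.2] and [Ne, §3]). Given an embedding $j$, choose a normal field $\nu$, nowhere zero on $M^\circ$, whose pushoff is nullhomologous in $\mathbb C^n\setminus j(M^\circ)$. For $n\ge4$, the homotopy class of
$$h_j=(dj(\zeta_1),\dots,dj(\zeta_n),\nu):M^\circ\to V$$
is a complete isotopy invariant of $j$.

If $j$ is Lagrangian, Theorem 2 lets us take $\nu=i\,dj(\partial_\theta)$. Then $h_j=g_j\cdot h_0$, where
$$g_j=(dj(\zeta_1),\dots,dj(\zeta_n)):M\to GL_n(\mathbb C)$$
and $h_0:M\to V$ does not depend on $j$. This proves (b).

The space $V$ is $(n-2)$-connected. The group $P=\pi_{n-1}V$ is $\mathbb Z$ for odd $n$ and $\mathbb Z/2$ for even $n$. Since $M^\circ$ has the homotopy type of an $(n-1)$-complex, $h_j$ is determined by the pullback of the fundamental class $\iota\in H^{n-1}(V;P)$. By the Künneth formula,
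$$h_j^*\iota=h_0^*\iota+(g_j\cdot v_0)^*\iota$$
for a fixed $v_0\in V$.

Let $\mathcal E$ be the complex bundle on the suspension $\Sigma M$ with clutching function $g_j$. Up to sign, the last term suspends to the primary obstruction $o\in H^n(\Sigma M;P)$ to $n+1$ real independent sections of $\mathcal E$. This obstruction is identified in [St, §38]. Note that $\Sigma M$ is homotopy equivalent to a wedge of spheres.

- For odd $n$, $o$ is the integral Bockstein of $w_{n-1}(\mathcal E)$. It is torsion, hence zero.
- For $n=2k$, $o=w_n(\mathcal E)=c_k(\mathcal E)\bmod 2$. On a wedge of spheres, $c_k$ is divisible by $(k-1)!$ by Bott's integrality theorem. So $o=0$ for $k\ge3$.

This proves (a).

For (c) we use two results of [Sk]. The Whitney invariant satisfies $2W(j)=\pm\mathrm{PD}\,e(\nu^\perp)$, where $\nu^\perp$ is the complement of $\nu$ in the normal bundle. Also, embeddings with equal Whitney invariants differ by connected sum with a knot. Here $M=T^3$, the bundle $\nu^\perp$ is trivial, and $H_1(M)$ is torsion free. So $W(j)=0$. ∎

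*Remark.* Borrelli's construction shows that $n=4$ is a true exception. By the Gromov–Lees h-principle, choose a Lagrangian immersion of $T^3$ whose frame map is homotopic to a degree one map onto $SU(2)\subset GL_3(\mathbb C)$. Its product with a circle is homotopic through Lagrangian immersions to an embedding [ALP]. For this embedding $c_2(\mathcal E)\ne0$ mod $2$, whereas $c_2(\mathcal E)=0$ for the Clifford torus. The construction for all even $n$ in [DE, §8] is flagged by its authors as containing errors, and by (a) no such examples exist for $n\ge6$.

## 3. Fronts and sheaves

The rest of the paper proves Proposition 5.

### 3.1 The front

Choose affine symplectic coordinates $\mathbb C^N=T^*\mathbb R^N$ in which $\Pi=T_0^*\mathbb R^N$ and $\lambda=[\xi\cdot dx]$. Let $\pi:L\to\mathbb R^N$ be the projection. Let $Z$ be a segment of the $x_1$-axis from $0$ to a point beyond $\pi(L)$. Both ends of $Z$ lie outside $\pi(L)$.

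Replace $\mathbb R^N$ by a large flat torus $X$ containing these sets. Put $Y=X\times S^1$, where $S^1=\mathbb R/\mathbb Z$. Since $\lambda$ is integral, there is $t:L\to S^1$ with $dt=\xi\cdot dx$. This gives a Legendrian
$$\Lambda=\{(x,t(p);\,dt-\xi\cdot dx):p=(x,\xi)\in L\}\subset S^*Y .$$
Let $T_s$ be rotation of $S^1$ by $s$. **Because $L$ is embedded, the Legendrians $T_s\Lambda$, $s\in S^1$, are pairwise disjoint.**

After a small Legendrian perturbation, which does not change $\lambda,\mu,c$, we may assume the following.

- $\Lambda$ is real analytic and $\pi$ has finite fibres.
- $\pi$ is transverse to $Z$, so $C=\pi^{-1}(Z)$ is a closed one-manifold representing $c$.
- The projection of $C$ to the $(x_1,\xi_1)$-plane has finitely many double points.
- The front $\Phi\subset Z\times S^1$ of $C$ has only cusps and transverse double points as singularities, and finitely many horizontal tangencies.

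For a regular point $p$ of $\pi$, let $e(p)=\operatorname{sign}\det d\pi_p$. The curve $C$ is oriented so that $x_1$ increases exactly where $e=+1$. For a cusp $z$, let $\sigma_z=+1$ if $C$ passes from the lower to the upper branch, and $\sigma_z=-1$ otherwise. The definition of $t$ and the usual cusp formula for the Maslov index give
$$\lambda(c)=\deg(t|_C),\qquad \mu(c)=\sum_z\sigma_z. \tag{1}$$

### 3.2 Results from microlocal sheaf theory

Sheaves take values in the stable ∞-category $D(\mathbb F_2)$ of unbounded complexes, with no finiteness condition. Hom denotes the mapping complex, and $SS^\infty F\subset S^*Y$ is the microsupport at infinity.

All our sheaves on $Y$ have $SS^\infty$ contained in finitely many of the $T_s\Lambda$. We call the values $s$ that occur the *levels* of the sheaf. Such sheaves carry Tamarkin's natural morphisms $\tau_s:F\to T_sF$ for $s\ge0$, which compose additively in $s$. They are the continuation maps of any Reeb flow that agrees with $T_s$ near $\bigcup_s T_s\Lambda$.

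We use five known facts.

**(S1) Microsheaves** ([KS, §§6.6, 7.5], [Gu, Part 10], [NS, §6]). There is a locally constant sheaf of categories $\mu sh_\Lambda$ on $\Lambda\cong L$ with stalk $D(\mathbb F_2)$. Put $\mathcal M=\mu sh_\Lambda(\Lambda)$. Microlocalisation is an exact functor $F\mapsto mF\in\mathcal M$ with
$$\operatorname{Hom}(mF,mG)=\Gamma(\Lambda;\mu hom(F,G)).$$
We have $mF=0$ exactly when $0$ is not a level of $F$.

At a regular point $p$ of $\pi$, the microstalk $A\mapsto A_p$ trivialises the stalk of $\mu sh_\Lambda$. Transport along a path from $p$ to $q$ shifts degrees by the Maslov index of the path, up to sign. This shift is even exactly when $e(p)=e(q)$.

**(S2) Isotopies** [GKS]. A contact isotopy of $S^*Y$ induces an autoequivalence of sheaves on $Y$ that moves $SS^\infty$ accordingly. It fixes $F$, up to isomorphism, if its Hamiltonian vanishes near $SS^\infty F$.

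**(S3) Perturbation and the Sato–Sabloff sequence** ([Ku, Proposition 3.18], [KL, Theorem 4.3]). If $F$ and $T_{s'}G$ have no common level for all $0<s'\le s$, then $\tau_s$ induces an isomorphism $\operatorname{Hom}(F,G)\cong\operatorname{Hom}(F,T_sG)$. For any $F,G$ and small $\eta>0$, there is a fibre sequence
$$\operatorname{Hom}(F,T_{-\eta}G)\to\operatorname{Hom}(F,G)\to\Gamma(S^*Y;\mu hom(F,G)).$$

**(S4) Doubling** ([Gu, Part 11]; for these coefficients, [NS, §7] and [KL, §4]). For all small $\varepsilon>0$ there is an exact functor $w^\varepsilon$ from $\mathcal M$ to sheaves with levels in $\{0,\varepsilon\}$. It is glued from the local functors $F\mapsto\operatorname{fib}(F\to T_\varepsilon F)$ on local representatives. In particular, there are natural isomorphisms
$$m\,w^\varepsilon A\cong A,\qquad m\,T_{-\varepsilon}w^\varepsilon A\cong A[-1],$$
and $w^\varepsilon A$ is supported in the union of the fronts of $T_s\Lambda$ for $0\le s\le\varepsilon$. This is the functor of [KL], up to a translation and a shift.

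**(S5) Local models** ([STZ, §3]; these follow from the microlocal Morse lemma). Suppose exactly one sheet of the front of $F$ passes through $y$, and that it comes from a regular point $p$ at level $s$. There is a natural map $F_{y+}\to F_{y-}$ from the stalk just above the sheet to the stalk just below. Its fibre is
$$F^y:=(mT_{-s}F)_p .$$
On a surface, the four such maps around a transverse double point of the front form a cartesian square. At a cusp, the composite of the maps across the two branches is an isomorphism.

Restriction to $Z\times S^1$ is noncharacteristic for our sheaves. So the last two statements apply to their restrictions, whose fronts are unions of translates of $\Phi$.

### 3.3 Doubling is a left adjoint

Lemma 7 below is a variant of the adjunction in [KL]. We prove it because we need to allow a level exactly at $\varepsilon$.

**Lemma 6.** *For all small $\varepsilon$ and all $A\in\mathcal M$, the morphism $\tau_{1/4}$ vanishes on $w^\varepsilon A$.*

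*Proof.* Put $\delta=1/(4N+4)$. Given $x\in X$, cut $S^1$ into arcs of length less than $\delta$ at heights that miss the front over $x$. For small $\varepsilon$, the support of $w^\varepsilon A$ misses these heights over a neighbourhood $U$ of $x$. Over $U$ the sheaf is then a direct sum of sheaves, each supported over one arc. Each summand has support disjoint from that of its $\delta$-translate, so $\tau_\delta=0$ over $U$.

Finitely many such $U$ cover $X$. Refine this cover to one by $N+1$ open sets, each a disjoint union of open subsets of the sets $U$. Then $\tau_\delta$ vanishes over each of these $N+1$ sets.

If $f$ vanishes on an open set $O$ and $g$ vanishes on $O'$, then $gf$ vanishes on $O\cup O'$. Indeed, on that union $f$ and $g$ factor through sheaves with disjoint closed supports. Hence $\tau_{(N+1)\delta}=0$. ∎

**Lemma 7.** *Let $\varepsilon$ be small, and suppose that $G$ has no level in the open interval $(0,\varepsilon)$. Then $m$ induces an isomorphism*
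$$\operatorname{Hom}(w^\varepsilon A,G)\cong\operatorname{Hom}(A,mG).$$

*Proof.* Write $D=w^\varepsilon A$.

*Step 1: if $G$ has no level in $[0,\varepsilon)$, then $\operatorname{Hom}(D,G)=0$.* By (S3) we may replace $G$ by a small positive translate, which has no level in $[0,\varepsilon]$.

A contact Hamiltonian equal to $h(s)$ on each $T_s\Lambda$ permutes these Legendrians by the flow of $h(s)\partial_s$. So by (S2) we may move all levels of $G$ into $[\frac13,\frac23]$ while fixing $D$. By (S3), the map $\operatorname{Hom}(D,G)\to\operatorname{Hom}(D,T_{1/4}G)$ is then an isomorphism. It is also zero, by naturality of $\tau$ and Lemma 6.

*Step 2: the lemma holds if $G$ has no level in $(0,\varepsilon]$.* The only possible common level of $D$ and $G$ is $0$, so the third term of the Sato–Sabloff sequence is $\operatorname{Hom}(A,mG)$. The first term vanishes by Step 1.

*Step 3: the general case.* Choose a small $\varepsilon'>0$ such that $G$ has no level in $(\varepsilon,\varepsilon+\varepsilon']$. Step 2, applied to $w^{\varepsilon'}$ and $T_{-\varepsilon}G$, gives a morphism
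$$K=T_\varepsilon w^{\varepsilon'}(mT_{-\varepsilon}G)\longrightarrow G$$
that is an isomorphism microlocally at level $\varepsilon$. Its cone therefore satisfies the hypothesis of Step 2. Moreover $mK=0$, and $\operatorname{Hom}(D,K)=0$ by Step 1. The lemma for $G$ follows. ∎

Fix a large integer $Q$ and put $\varepsilon=1/Q$. Let $\mathcal C$ be the category of sheaves with levels in $\varepsilon\mathbb Z/\mathbb Z$. For $k\in\mathbb Z/Q$, set
$$m_k=m\,T_{-k\varepsilon},\qquad w_k=T_{k\varepsilon}w^\varepsilon .$$
By Lemma 7, $w_k:\mathcal M\to\mathcal C$ is left adjoint to $m_k$. By (S4),
$$m_kw_k=\mathrm{id},\qquad m_{k+1}w_k=[-1],\qquad m_jw_k=0\ \text{ for all other } j. \tag{2}$$

## 4. A tower of doubled sheaves

### 4.1 The universal microsheaf

Fix a regular point $p_0$ with $e(p_0)=1$. The functor $A\mapsto A_{p_0}$ has a left adjoint, namely induction from the base point. Let $E\in\mathcal M$ be its value on $\mathbb F_2$, and put
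$$R=H^*\operatorname{Hom}(E,E)=H^*(E_{p_0}).$$

The space of linear autoequivalences of $D(\mathbb F_2)$ is the discrete group of shifts. So by (S1), $\mathcal M$ is the category of local systems of complexes on $L$, twisted only by the Maslov class. Hence $R$ is the Pontryagin ring $H_*(\Omega L;\mathbb F_2)$, with each component of $\Omega L$ regraded by its Maslov index, which is even.

Each circle factor of $L$ contributes a Laurent variable. Each factor $S^d$ with $d\ge3$ odd contributes a polynomial variable of even degree. We obtain the only consequence of the topology of $L$ that we need:

> $R$ is a finitely generated commutative integral domain, concentrated in even degrees.

For every regular point $p$, the $R$-module $H^*(E_p)$ is free of rank one. It lies in even degrees if $e(p)=1$ and in odd degrees if $e(p)=-1$.

### 4.2 Operators

Choose homogeneous algebra generators $r_1,\dots,r_g$ of $R$, of degrees $d_1,\dots,d_g$. An *object with operators* is an object $A$ with morphisms $X_i:A\to A[d_i]$. **No relations are imposed on the $X_i$.** A morphism of such objects includes, for each $i$, a homotopy making it commute with $X_i$.

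Cones and sequential colimits of objects with operators again have operators. Exact functors and their natural transformations respect this structure. We give $E$ the operators $r_i$.

### 4.3 The construction

**Lemma 8.** *There exist $a\in\{1,2,\dots,\infty\}$ and objects with operators $G_k\in\mathcal C$, for integers $0\le k\le aQ$, such that $G_0=0$ and*
$$G_{k+1}=\operatorname{cone}\big(\delta_k:w_kE[-1]\to G_k\big)$$
*as objects with operators. They have the following properties.*

1. *$m_jG_k=0$ unless $j\equiv0$ or $j\equiv k \pmod Q$. If $Q\nmid k$, the map $E=m_0G_1\to m_0G_k$ is an isomorphism.*
2. *For $1\le k<aQ$, the map $m_k(\delta_k)$ is split injective in $\mathcal M$.*
3. *The map $m_{k+1}(\delta_k)$ is zero in $\mathcal M$ unless $k+1=aQ$. In that case it is a nonzero element $W:E[-2]\to E$ of $R$.*

*Proof.* Take $\delta_0=0$, so that $G_1=w_0E$. For $k\ge1$, the maps $G_1\to G_k\to w_{k-1}E$ induce
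$$\alpha_k:E\to m_0G_k,\qquad \gamma_k:m_kG_k\to E[-1].$$
We maintain the following inductive hypothesis, which holds for $k=1$ by (2).

- $m_jG_k=0$ for $j\not\equiv0,k$.
- If $Q\nmid k$, then $\alpha_k$ and $\gamma_k$ are isomorphisms.
- If $Q\mid k$, then $E\xrightarrow{\alpha_k}m_0G_k\xrightarrow{\gamma_k}E[-1]$ is a split cofibre sequence in $\mathcal M$.

In either case $\gamma_k$ has a section $\rho$, and the fibre of $\gamma_k$ is $0$ or $E$. Let $\delta_k$ be adjoint to $\rho$, so that $m_k(\delta_k)=\rho$.

We claim that $\delta_k$ commutes with each operator up to homotopy. By adjunction, it suffices to compare
$$m_k(X_i)\circ\rho\quad\text{and}\quad\rho\circ r_i\ :\ E[-1]\to m_kG_k[d_i].$$
These agree after composing with $\gamma_k$, because $\gamma_k$ commutes with the operators. Their difference therefore lifts to a map from $E[-1]$ to $0$ or to $E[d_i]$. Such a map vanishes, since $R$ has no odd part. Choose the homotopies and define $G_{k+1}$ as the cone.

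By (2), only $m_k$ and $m_{k+1}$ change. First, $m_kG_{k+1}=\operatorname{cone}\rho$. This is $0$ if $Q\nmid k$, and it is identified with $E$ by $\alpha_{k+1}$ if $Q\mid k$.

Next, if $Q\nmid k+1$, then $m_{k+1}G_k=0$, so $\gamma_{k+1}$ is an isomorphism. If $Q\mid k+1$, then $m_{k+1}G_k=E$, and we have a cofibre sequence
$$E[-2]\xrightarrow{W}E\xrightarrow{\alpha_{k+1}}m_0G_{k+1}\xrightarrow{\gamma_{k+1}}E[-1],\qquad W=m_{k+1}(\delta_k).$$
If $W=0$, the sequence splits and the induction continues. If $W\ne0$, we stop and set $a=(k+1)/Q$. If we never stop, we set $a=\infty$. ∎

## 5. A secondary Euler characteristic

Let $B=\mathbb F_2\langle X_1,\dots,X_g\rangle$ be the free algebra, which surjects onto $R$. Call a $B$-module *finite* if it has a finite filtration whose quotients are finitely generated $R$-modules. Define its *rank* as the sum of the $R$-ranks of these quotients.

The rank is well defined by the Schreier refinement theorem. Since $R$ is Noetherian, finite modules are closed under submodules, quotients and extensions. Rank is additive in short exact sequences.

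If $A$ is a complex with operators, then $H^{\rm ev}A$ and $H^{\rm odd}A$ are $B$-modules. Call $A$ finite if both are finite. For a $\mathbb Z/2$-graded finite module, let $\chi$ be the even rank minus the odd rank, and write $\chi(A)=\chi(H^*A)$. Thus $\chi(E_p)=e(p)$.

For a morphism $f$ of finite complexes with operators, put
$$\kappa(f)=\chi(\ker H^*f).$$

**Lemma 9.** *Write $A_1/A_0$ for the cone of a map $A_0\to A_1$.*

*(a) For $A_0\xrightarrow{f}A_1\xrightarrow{g}A_2$,*
$$\kappa(f)+\kappa(g)=\kappa(gf)+\kappa(A_1/A_0\to A_2/A_0).$$

*(b) For a commutative square with sides $A_0\to A_1\to A_3$ and $A_0\to A_2\to A_3$, the number*
$$\kappa(A_0\to A_1)+\kappa(A_1\to A_3)+\kappa(A_2/A_0\to A_3/A_1)$$
*is unchanged when the indices $1$ and $2$ are exchanged.*

*Proof.* (a) In cohomology there is an exact sequence
$$0\to\ker f\to\ker gf\to\ker g\to\operatorname{coker}f .$$
So $\kappa(f)+\kappa(g)-\kappa(gf)$ is $\chi$ of the image of $\ker g$ in $\operatorname{coker}f\subset H^*(A_1/A_0)$. This is the image of the composite
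$$H^{*-1}(A_2/A_1)\to H^*A_1\to H^*(A_1/A_0),$$
which is the kernel of $H^*(A_1/A_0)\to H^*(A_2/A_0)$.

(b) Put $S=A_1/A_0\oplus A_2/A_0$. Apply (a) to $A_0\to A_1\to A_3$, and also to $A_1/A_0\to S\to A_3/A_0$, whose first map is split injective. Together these show that the number in question equals
$$\kappa(A_0\to A_3)+\kappa(S\to A_3/A_0),$$
which is symmetric. ∎

## 6. Counting along the front

Call a sheaf with operators $F\in\mathcal C$ *admissible* if its microstalks are finite and it vanishes over the ends of $Z$. All $w_kE$ and $G_k$ are admissible.

Orient the line $Z\times\{t\}$ by increasing $x_1$. By §3.1, distinct translates of $\Phi$ meet in finitely many points. So for all but finitely many $t$, the line crosses $\bigcup_kT_{k\varepsilon}\Phi$ transversally, at smooth points lying on a single sheet. We consider only such $t$. By (S5), the stalks of an admissible sheaf between crossings are finite.

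At a crossing $y$, put $s_y=+1$ if the line passes from above the sheet to below it, and $s_y=-1$ otherwise. Let $p_y\in C$ be the corresponding point. Then $s_ye(p_y)$ is the sign of $dt$ along $C$ at $p_y$. So (1) gives, for each $k$,
$$\sum_{y\in T_{k\varepsilon}\Phi}s_y\,e(p_y)=\lambda(c). \tag{3}$$
Define
$$I_t(F)=\sum_y s_y\,\kappa(F_{y+}\to F_{y-}).$$

**Lemma 10.** *For a cofibre sequence $F'\to F\to F''$ of admissible sheaves,*
$$I_t(F)=I_t(F')+I_t(F'')+\sum_y s_y\,\kappa\big((F')^y\to F^y\big).$$

*Proof.* Apply Lemma 9(b) to the square of stalks of $F'$ and $F$ on the two sides of $y$. The cone of $F_{y+}\to F_{y-}$ is $F^y[1]$, and a shift changes the sign of $\kappa$. We get
$$\begin{aligned}\kappa(F_{y+}\to F_{y-})={}&\kappa(F'_{y+}\to F'_{y-})+\kappa(F''_{y+}\to F''_{y-})+\kappa\big((F')^y\to F^y\big)\\&+\kappa(F'_{y-}\to F_{y-})-\kappa(F'_{y+}\to F_{y+}).\end{aligned}$$
Multiply by $s_y$ and sum over $y$. The terms on the second line telescope to zero, because the sheaves vanish at both ends. ∎

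**Lemma 11.** *If $Q$ is large enough, then*
$$\sum_{k=0}^{Q-1}I_t(w_kE)=Q\lambda(c)-\mu(c).$$

*Proof.* Put $D=w_0E$, and let $t_z$ be the height of a cusp $z$ of $\Phi$. We show that
$$I_t(D)=\lambda(c)-\sum_{z:\ t\in(t_z,\,t_z+\varepsilon)}\sigma_z. \tag{4}$$

First fix a height $t_*$ that is not the height of a singularity or horizontal tangency of $\Phi$. For small $\varepsilon$, the line at height $t_*$ meets the support of $D$ in short disjoint intervals, one for each crossing $y$ with $\Phi$. Read from above to below, the stalks there are $0\to E_{p_y}\to0$. The interval contributes $s_ye(p_y)$, so (4) holds at $t_*$ by (3).

For small $\varepsilon$, the front $\Phi\cup T_\varepsilon\Phi$ has only cusps and transverse double points. The number $\kappa(D_{y+}\to D_{y-})$ is constant along each of its edges. The sum defining $I_t(D)$ makes sense along any path transverse to this front. So for $t<t'$, the difference $I_t(D)-I_{t'}(D)$ is the total of these sums over small counterclockwise loops around the singular points between the two heights. We compute each local sum.

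*Double points.* The square in (S5) is cartesian, so the induced maps between cones are isomorphisms. By Lemma 9(b), the loop contributes $0$.

*Cusps of $\Phi$.* Let $f$ and $g$ be the maps across the upper and lower branches at a cusp $z$, and let $p$ lie on the upper branch. Since $gf$ is an isomorphism, Lemma 9(a) gives
$$\kappa(f)+\kappa(g)=\chi(\operatorname{cone}f)=-e(p).$$
If the branches lie to the left of $z$, the loop crosses them downwards, and $\sigma_z=-e(p)$. If they lie to the right, the loop crosses them upwards, and $\sigma_z=e(p)$. In both cases the loop contributes $\sigma_z$.

*Cusps of $T_\varepsilon\Phi$.* The microstalks are shifted by one, so the loop around $T_\varepsilon z$ contributes $-\sigma_z$.

Thus, as $t$ increases, $I_t(D)$ changes by $-\sigma_z$ at $t_z$ and by $+\sigma_z$ at $t_z+\varepsilon$. This proves (4).

Finally, $I_t(w_kE)=I_{t-k\varepsilon}(D)$. Exactly one of the $Q$ heights $t-k\varepsilon$ lies in each interval $(t_z,t_z+\varepsilon)$. Summing (4) and using (1) proves the lemma. ∎

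**Proof of Proposition 5.** Take the tower of Lemma 8, and fix a generic $t$.

*The tower stops.* Suppose $a=\infty$, and take the colimit over $k$ of the stalks of $G_k$ along $Z\times\{t\}$. These colimits vanish at both ends of the line. By Lemma 8(1), the complex $\operatorname{colim}_k G_k^y$ is $E_{p_y}$ when $y\in\Phi$, and it is zero at all other crossings. So the colimit stalks are finite, and additivity of $\chi$ gives
$$\sum_{y\in\Phi}s_ye(p_y)=0.$$
By (3), this says $\lambda(c)=0$, contrary to hypothesis. Hence $a$ is a positive integer.

*First computation.* By Lemma 8, $m_jG_{aQ}=0$ for $j\not\equiv0$, and $m_0G_{aQ}=\operatorname{cone}W$. Since $W$ is a nonzero element of the domain $R$, the module $R/WR$ has rank zero. Thus every microstalk of $G_{aQ}$ has rank zero in both parities. Starting from one end of the line, (S5) shows the same for all stalks between crossings. Therefore
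$$I_t(G_{aQ})=0. \tag{5}$$

*Second computation.* Apply Lemma 10 to $G_k\to G_{k+1}\to w_kE$ for $0\le k<aQ$. In cohomology, the kernel of $G_k^y\to G_{k+1}^y$ is the image of the map induced by $\delta_k$. By (2) and Lemma 8, this image is nonzero in only two cases.

- If $1\le k<aQ$ and $y\in T_{k\varepsilon}\Phi$, the image is a copy of $H^*(E_{p_y}[-1])$. By (3), each such $k$ contributes $-\lambda(c)$.
- If $k+1=aQ$ and $y\in\Phi$, the image is a copy of $H^*(E_{p_y}[-2])$, since multiplication by $W$ is injective. This contributes $+\lambda(c)$.

Summing over $k$ and using Lemma 11 gives
$$I_t(G_{aQ})=a\big(Q\lambda(c)-\mu(c)\big)-(aQ-1)\lambda(c)+\lambda(c)=2\lambda(c)-a\mu(c).$$
Together with (5), this proves $2\lambda(c)=a\mu(c)$. ∎

## References

[AK] M. Abouzaid, T. Kragh, *Simple homotopy equivalence of nearby Lagrangians*, Acta Math. 220 (2018).

[AI] T. Asano, Y. Ike, *Sheaf quantization and intersection of rational Lagrangian immersions*, arXiv:2005.05088.

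[ALP] M. Audin, F. Lalonde, L. Polterovich, *Symplectic rigidity: Lagrangian submanifolds*, in Holomorphic Curves in Symplectic Geometry, Birkhäuser, 1994.

[Bo] V. Borrelli, *New examples of Lagrangian rigidity*, Israel J. Math. 125 (2001).

[C] L. Côté, *On linking of Lagrangian tori in ℝ⁴*, arXiv:1806.07853.

[CD] L. Côté, G. Dimitroglou Rizell, *Linking of Lagrangian tori and embedding obstructions in symplectic 4-manifolds*, arXiv:1909.04753.

[Da] M. Damian, *Floer homology on the universal cover, Audin's conjecture and other constraints on Lagrangian submanifolds*, Comment. Math. Helv. 87 (2012).

[DE] G. Dimitroglou Rizell, J. D. Evans, *Unlinking and unknottedness of monotone Lagrangian submanifolds*, Geom. Topol. 18 (2014); arXiv:1211.6633.

[DGI] G. Dimitroglou Rizell, E. Goodman, A. Ivrii, *Lagrangian isotopy of tori in S²×S² and ℂP²*, Geom. Funct. Anal. 26 (2016).

[EP] Y. Eliashberg, L. Polterovich, *New applications of Luttinger's surgery*, Comment. Math. Helv. 69 (1994).

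[Gu] S. Guillermou, *Sheaves and symplectic geometry of cotangent bundles*, Astérisque 440 (2023).

[GKS] S. Guillermou, M. Kashiwara, P. Schapira, *Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems*, Duke Math. J. 161 (2012).

[HH] A. Haefliger, M. Hirsch, *On the existence and classification of differentiable embeddings*, Topology 2 (1963).

[KS] M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer, 1990.

[Ku] C. Kuo, *Wrapped sheaves*, arXiv:2102.06791.

[KL] C. Kuo, W. Li, *Spherical adjunction and Serre functor from microlocalization*, arXiv:2210.06643.

[Li] S. Li, *Floer theory on based loops and fundamental groups of Lagrangians in ℂⁿ*, arXiv:2611.06574.

[NS] D. Nadler, V. Shende, *Sheaf quantization in Weinstein symplectic manifolds*, arXiv:2007.10154.

[Ne] S. Nemirovski, *Unknotting Lagrangian S¹×Sⁿ⁻¹ in ℝ²ⁿ*, arXiv:2408.10916.

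[STZ] V. Shende, D. Treumann, E. Zaslow, *Legendrian knots and constructible sheaves*, Invent. Math. 207 (2017).

[Sk] A. Skopenkov, *A classification of smooth embeddings of 3-manifolds in 6-space*, Math. Z. 260 (2008).

[St] N. Steenrod, *The Topology of Fibre Bundles*, Princeton University Press, 1951.
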